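# BKL oscillations without symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct open sets of initial data for the Einstein vacuum equations in 3+1 dimensions, with no symmetry, whose developments have spacelike curvature singularities. For generic data in these sets, the solution passes through infinitely many Kasner epochs, governed by the Kasner map, along a large set of timelines. For smooth data this set has Hausdorff dimension arbitrarily close to 3. For Gevrey data it has measure arbitrarily close to full.

## 1. Introduction

Belinskii, Khalatnikov and Lifshitz (BKL) [1] predicted that near a generic spacelike vacuum singularity, spatial points decouple and each sees an infinite sequence of Kasner epochs. The exponents of an epoch, and the rule giving the next one, are
$$p(u)=\frac{(-u,\;1+u,\;u+u^2)}{1+u+u^2},\qquad \mathcal K(u)=\begin{cases}u-1,&u\ge2,\\ 1/(u-1),&1<u<2.\end{cases}$$

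### Previous results

- **Non-oscillatory singularities.** Fournodavlos, Rodnianski and Speck [2] proved stable big bang formation in the whole subcritical regime. This has been extended to general data, complete asymptotics and localized data [3,4]. That regime is empty for 3+1 vacuum, where Kasner-like solutions without symmetry have been constructed from the singularity [5]. The paper [2] records Dafermos's problem of finding *any* open set of 3+1 vacuum data without symmetry whose developments have a spacelike singularity.
- **Homogeneous oscillations.** Ringström [6] proved the Bianchi IX attractor theorem, and Brehm [7] proved that particle horizons form almost surely. Solutions following the Kasner map were constructed in [8], and a positive measure set of them by Béguin and Dutilleul [9].
- **Inhomogeneous bounces.** Berger and Moncrief [10] transformed Bianchi IX solutions into special U(1)-symmetric ones. Li [11] proved that a bounce occurs in Gowdy symmetry. Without symmetry, Petersen [12] described the linear instability of Kasner spacetimes.

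To my knowledge, no solution without symmetry was previously known to undergo infinitely many bounces.

### Results

Given vacuum data $(g,k)$ and an initial lapse $N>0$, let $t$ solve $\Box t=0$, and transport spatial coordinates along the normals. The metric is then $-N^2dt^2+g(t)$, with $k=-\partial_tg/(2N)$. Time is oriented towards the singularity. The *timeline* of $x$ is the curve $t\mapsto(t,x)$.

**Definition.** A *BKL timeline* is one that exists for all $t\ge0$ and has the following properties.

1. *Singularity.* It has finite proper length, and the Kretschmann scalar is unbounded on it.
2. *Silence.* The cross-sections $\{t=\text{const}\}$ of its causal past shrink to $x$.
3. *Locality.* After normalization by the mean curvature, the spatial derivative terms in the frame equations of Lemma 1 tend to zero along it, and the variables approach the set of Bianchi I and II vacuum states.
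4. *Kasner map.* The interval $[0,\infty)$ is divided into epochs $I_0,I_1,\dots$, separated by Bianchi II transitions. There is an irrational $u_0>1$ such that on $I_j$ the eigenvalues of $k/\operatorname{tr}k$ are $p(\mathcal K^ju_0)+o(1)$ as $t\to\infty$.

It is *oscillatory* if there are infinitely many epochs.

Let $\mathcal G^s$ be the Banach algebra of functions on $\mathbb T^3=(\mathbb R/2\pi\mathbb Z)^3$ with norm $\sum_\xi(1+|\xi|)^se^{|\xi|^{1/2}}|f_\xi|$, where $f_\xi$ are the Fourier coefficients. *Gevrey data* are solutions $(g,k)\in\mathcal G^2\times\mathcal G^1$ of the constraints. This class is not quasi-analytic.

**Theorem 1.** *Let $\varepsilon_0>0$.*

*(a) There is a nonempty open set $\mathcal U$ of smooth vacuum data on $\mathbb T^3$ with the following property. For every datum in $\mathcal U$ and a suitable initial lapse, there is a set $G\subset\mathbb T^3$ of Hausdorff dimension greater than $3-\varepsilon_0$, all of whose timelines are BKL timelines.*

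*(b) There is a nonempty open set $\mathcal U$ of Gevrey vacuum data for which the same holds with $|G|>(1-\varepsilon_0)|\mathbb T^3|$. For almost every $x\in G$, the continued fraction of $u_0(x)$ has the Gauss–Kuzmin statistics.*

*(c) In both cases, for a residual subset of $\mathcal U$, all these timelines are oscillatory.*

By silence, distinct timelines in $G$ eventually have disjoint pasts. In this sense (a) answers Dafermos's problem. Parts (b) and (c) prove the BKL picture along most timelines, for generic data in an open set. The remaining timelines, which may form spikes, are not described. In particular, I do not claim that the singular points found here fill an open piece of a hypersurface, or that strong cosmic censorship holds.

### Method

We follow one timeline at a time, on a ball that shrinks exponentially but much more slowly than the particle horizon. High derivatives grow at a rate independent of their order, as in [2], so the shrinking damps all derivatives above some order. The solution on the ball is therefore close to a polynomial. Control can be lost only when the Kasner parameter nearly degenerates or when the timeline lies very near the zero set of such a polynomial. Both events have small total measure. A separate argument shows that generically the bounces never stop.

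Localization by a hyperbolic gauge appears in [4], and a shrinking domain was used numerically in [13]. The variables are a variant of those in [14], with the harmonic slicing of [15]. The decay of $\operatorname{cof}n$ below is the analogue of the decay of the products $N_iN_j$ in [6].

## 2. The equations

Let $e_a$ be a Fermi-transported orthonormal frame, so that $\dot e_a=K_{ab}e_b$ with $K_{ab}=Nk(e_a,e_b)$. We call $(e,k,N)|_{t=0}$ *gauged data*. Define
$$E_a=Ne_a,\qquad P=(\operatorname{tr}K)I-K,\qquad [E_a,E_b]=\epsilon_{abc}\Gamma_{cd}E_d,$$
$$n=\operatorname{sym}\Gamma,\qquad \nu=\operatorname{tr}n,\qquad \omega_a=\epsilon_{abc}\Gamma_{bc},\qquad w_a=\omega_a+2E_a\log N.$$
Put $U=(P,\Gamma,w)$ and $\Omega=(\omega,w)$. We write
$$(\operatorname{curl}\Gamma)_{ab}=\epsilon_{acd}E_c\Gamma_{db},\qquad(\operatorname{div}P)_b=E_aP_{ab},\qquad (Ew)_{ab}=E_aw_b.$$
The symbol $*$ denotes a bilinear expression with constant coefficients.

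**Lemma 1.** *Let $H=\operatorname{tr}n^2-\tfrac12\nu^2+|P|^2-\tfrac12(\operatorname{tr}P)^2$. A vacuum solution satisfies*
$$\begin{aligned}
\dot E_a&=-P_{ab}E_b,\qquad \dot N=-\tfrac12(\operatorname{tr}P)N,\\
\dot P&=\operatorname{sym}(\operatorname{curl}\Gamma+Ew)-2n^2+\nu n+HI+\Omega*(\Gamma,w),\\
\dot\Gamma&=-\operatorname{curl}P-K\Gamma-\Gamma K,\\
\dot w&=-\operatorname{div}P-Pw,\qquad \dot\omega=E\operatorname{tr}P-\operatorname{div}P-P\omega,
\end{aligned}\tag{1}$$
*and the constraints*
$$H=-2\operatorname{div}w+\Omega*(\Gamma,w),\qquad (\operatorname{div}P)_a=\epsilon_{abc}(nP)_{bc}+(\Omega*P)_a.\tag{2}$$

*Proof.* The condition $\Box t=0$ says that $N/\sqrt{\det g}$ is constant in time. This gives the first line. Differentiating the definitions of $\Gamma,\omega,w$ gives the last two lines.

The frame $E_a$ is orthonormal for $h=N^{-2}g$. Put $f=\log N$. The ADM equation $\dot K=N^2\mathrm{Ric}_g-N\nabla_g^2N$ and the conformal change formulas give
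$$\dot P=-\mathrm{Ric}_h+2\nabla_h^2f-2\,df\otimes df+N^2R_gI,\qquad N^2R_g=R_h-4\Delta_hf-2|df|^2.$$
Koszul's formula gives $h(\nabla_{E_a}E_b,E_c)=\epsilon_{bcd}(\tfrac12\nu\delta_{ad}-\Gamma_{da})$, and hence
$$\mathrm{Ric}_h=-\operatorname{sym}(\operatorname{curl}\Gamma+E\omega)+2n^2-\nu n-(\operatorname{tr}n^2-\tfrac12\nu^2)I+\omega*\Gamma.$$
The Hamiltonian constraint is $N^2R_g=|P|^2-\frac12(\operatorname{tr}P)^2$. This gives the equation for $P$ and the first part of (2). The second part is the momentum constraint. ∎

We use these equations in two ways. Eliminating $H$ by (2) gives the *ODE form*, in which we treat the terms $E_aU$ as sources. Alternatively, keep $H$ and use (2) to change $-\operatorname{div}P$ into $+\operatorname{div}P$ in the equation for $w$. This gives
$$\dot U=\mathsf A^aE_aU+\mathsf Q(U,U),\qquad \dot E=-PE,\tag{3}$$
with $\mathsf A^a$ and $\mathsf Q$ constant. The matrices $\mathsf A^a$ are symmetric, because
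$$\langle P,\operatorname{curl}\Gamma+Ew\rangle-\langle\Gamma,\operatorname{curl}P\rangle+\langle w,\operatorname{div}P\rangle=E_c(\epsilon_{acd}P_{ab}\Gamma_{db}+P_{cb}w_b).$$

A *cone* is a region $\{|y-x|\le r(t)\}$, with $r$ Lipschitz, on whose lateral boundary $-\dot r>C_0|E|$. The absolute constant $C_0$ is chosen so that this boundary is spacelike and outgoing for both (3) and the metric.

We use the standard local theory of symmetric hyperbolic systems. Solutions on cones are unique, agree on overlaps, and continue smoothly while they remain bounded in $C^1$. Existence on a compact cone is an open condition on the data and on $x$, and the solution depends smoothly on parameters.

A solution of (3) with vacuum data is a vacuum solution. Indeed, a local vacuum development can be put in our gauge and then solves (3), so uniqueness and continuity along a lens-shaped spacelike foliation apply. The same holds for the linearized equations. Past-directed causal curves stay in the cone, so cones lie in the maximal globally hyperbolic development.

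Sections 3–6 prove the following local result.

**Theorem 2.** *Fix a cube $Q\subset\mathbb R^3$ and constants $\Lambda\ge1$, $\varepsilon_0>0$. Consider smooth gauged vacuum data on a fixed neighbourhood of $Q$ with*
$$|\partial^\iota P|\le\Lambda^{\ell+1}(\ell!)^2,\qquad|\partial^\iota(E,\Gamma,w)|\le\varepsilon\Lambda^{\ell+1}(\ell!)^2\qquad(|\iota|=\ell\le m_*).$$
*Assume that the eigenvalues $\lambda_1>\lambda_2>\lambda_3$ of $P$ and their gaps are at least $1/\Lambda$. Assume that $u_{\rm in}=(\lambda_2/\lambda_3)^{1/2}$ satisfies $|\partial_1u_{\rm in}|\ge1/\Lambda$.*

*(a) For a sufficiently large finite $m_*$ and all small $\varepsilon$, there is a set $G\subset Q$ of BKL timelines with $\dim_HG>3-\varepsilon_0$.*

*(b) For $m_*=\infty$ and all small $\varepsilon$, there is such a set with $|G|>(1-\varepsilon_0)|Q|$, and preimages of null sets under $u_0$ are null.*

*Each $x\in G$ is either oscillatory or a Kasner-like point in the sense of Section 6.*

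## 3. Following one timeline

### Norms

For $f$ on $B(x,r)$, let $\hat f(y)=f(x+ry)$ on the unit ball. Set
$$|f|_\ell=(\ell!)^{-2}\max_{|\iota|=\ell}\|\partial^\iota\hat f\|,$$
using the supremum norm for $\ell\le2$ and the $L^2$ norm for $\ell\ge3$. With $m_*\ge5$, put
$$[f]=\sum_{1\le\ell\le m_*}|f|_\ell,\qquad\|f\|=|f|_0+[f],\qquad\mathcal E=\|E\|/r.$$
We write $[f]_{\le m}$ and $[f]_{>m}$ for the two parts of the sum. Let $\kappa(t)=\operatorname{tr}P(t,x)$ and $z=-\dot r/r$. Time derivatives of norms are upper Dini derivatives.

**Lemma 2.** *We have $\|fg\|\le C\|f\|\|g\|$. On a cone where $|U|\le4\kappa$, for $\ell\ge1$,*
$$\frac d{dt}|U|_\ell\le\Big(A\kappa-\frac{\ell z}2\Big)|U|_\ell+R_\ell,\qquad\sum_\ell R_\ell\le C[U]^2+C\mathcal E\sum_\ell\ell|U|_\ell,\tag{4}$$
*with $R_\ell\ge0$. The constants $A$ and $C$ are absolute, and in particular independent of $m_*$.*

*Proof.* In a Leibniz term of total order $\ell$, estimate the factor of lower order $i$ in $L^\infty$ using $H^2\subset L^\infty$. The resulting weight is at most $C(i+2)^4/\binom\ell i$, which is bounded since $\binom\ell i\ge2^i$. This proves the product estimate. It also bounds by $C[U]^2$ the terms of $\partial^\iota\mathsf Q(U,U)$ in which both factors are differentiated. The other terms give $A\kappa|U|_\ell$.

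For $\ell\ge3$ use the $L^2$ energy identity for (3). The boundary term has a good sign, and the scaling factor $r^{\ell-3/2}$ contributes $-(\ell-\frac32)z\le-\ell z/2$. Consider a commutator term with $i\ge1$ derivatives on $E$ and $i'=\ell+1-i$ on $U$, and let $h=\min(i,i')$. Its weight is at most
$$C\,i'(\ell+1)(h+2)^4\Big/\binom{\ell+1}{h}\le Ci'.$$
This gives the last sum in (4). For $\ell=1,2$, differentiate (3) pointwise and bound the derivative terms by $C\mathcal E[U]$. ∎

When $m_*=\infty$, apply the estimates to partial sums. They show that the full sums stay finite and right-continuous, and can only jump downwards. This suffices for the continuity arguments below.

### The stopping rule

Fix $x\in Q$. Let $L=\log(1/\varepsilon)$, which is always taken sufficiently large. Let $\sigma(t)$ be the least eigenvalue of $P(t,x)$. With $\gamma=10^{-3}$ and $\delta=10^{-5}$, define
$$\Phi(t)=L+\int_0^t\sigma,\qquad\eta=e^{-\sqrt\Phi},\qquad\chi=e^{-\gamma\Phi},\qquad\theta=e^{-\Phi/2}.$$

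A time is a *Kasner time* if $|\nu(t,x)|\le\chi$. The intervals of Kasner times are the *epochs*, and the complementary intervals are the *transitions*. A time is *active* if $|\nu(t,x)|>\eta^2$, and *quiet* otherwise. Define the radius by
$$r(0)=\varepsilon^\delta,\qquad z=\delta\sigma+4(A+2)\kappa\,\mathbf 1_{\rm active}.\tag{5}$$

Let $\alpha^2\ge\beta^2$ be the two smallest eigenvalues of $P$, and let $u=\alpha/\beta$. In case (a), let $M$ be a large constant, fixed in Section 6. In case (b), let $M=\Phi^{1/100}$. Let $T(x)\in[0,\infty]$ be the first time at which one of the following occurs:

- **(S1)** $[U]=\eta$;
- **(S2)** the time is a Kasner time and $\min(u-1,\,|u-2|,\,1/u)\le1/M$ at $x$.

We show that the solution exists on the cone up to time $T(x)$. To do so we assume, and later improve, the bounds
$$\sigma\ge e^{-\Phi^{1/10}},\qquad r\ge e^{-2\delta\Phi},\qquad|U(t,x)|\le3\kappa\le6\kappa(0).\tag{6}$$

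In Sections 3–6, constants may depend on $Q,\Lambda,\varepsilon_0$. The notations $f\lesssim g$ and $f=O(g)$ mean
$$|f|\le Ce^{C\Phi^{1/10}}g.$$
Such factors are absorbed by any positive power of $\eta$. Since $dt\lesssim d\Phi$, the integral from time $t$ onward of a fixed positive power of $\eta$, $\chi$ or $\theta$ is $\lesssim$ its value at $t$.

**Lemma 3 (locality).** *We have $\|E\|\le Ce^{-\Phi}$. On the whole ball, $|E_aU|+|\Omega|+|\operatorname{cof}n|\le\theta$, and*
$$\begin{gathered}\dot P=-\nu n+O(\theta),\qquad\dot n=-Kn-nK+O(\theta),\qquad n^2=\nu n+O(\theta),\\ [P,n]=O(\theta),\qquad(\operatorname{tr}P)^2-2|P|^2=\nu^2+O(\theta).\end{gathered}\tag{7}$$

*Proof.* Since $\|P-P(t,x)\|\le C\eta$, we have $\frac d{dt}\|E\|\le(-\sigma+C\eta)\|E\|$. This proves the first claim, so $\mathcal E\le Ce^{-(1-2\delta)\Phi}$.

If $\dot n=-Kn-nK$, then the cofactor matrix satisfies $(\operatorname{cof}n)^{\cdot}=-P\operatorname{cof}n-(\operatorname{cof}n)P$. Thus, at each point of the ball, (1) shows that $D=|\Omega|+|\operatorname{cof}n|$ obeys
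$$\dot D\le-(\sigma-C\eta)D+C\mathcal E,\qquad D(0)\le C\varepsilon.$$
Hence $D\lesssim e^{-(1-2\delta)\Phi}$. Now (7) follows from (1), (2) and the identity $\operatorname{cof}n=n^2-\nu n+(\operatorname{tr}\operatorname{cof}n)I$. ∎

In particular $C\mathcal E\le z/4$, so the region remains a cone. Also $|n|^2=\nu^2+O(\theta)$.

At a Kasner time, $|\dot P|\le C\chi^2$. The last equation of (7) reads $(\lambda_1-\alpha^2-\beta^2)^2=4\alpha^2\beta^2+O(\chi^2)$, and $\lambda_1\ge\alpha^2$. Up to $O(\chi^2)$, therefore,
$$\operatorname{spec}P=\{(\alpha+\beta)^2,\alpha^2,\beta^2\},\qquad\operatorname{spec}K=\{-\alpha\beta,\ \beta(\alpha+\beta),\ \alpha(\alpha+\beta)\}.\tag{8}$$
The second triple is proportional to $p(u)$.

**Lemma 4 (one bounce).** *Consider a transition starting at $s<T(x)$. Let $\alpha,\beta,u$ be the values at $(s,x)$, and put $c=2\alpha\beta$.*

*(i) Throughout the transition $\Phi\le1.01\,\Phi(s)$. If it is completed, $\Phi$ has grown by a factor of at least $1+\gamma/(7u)$.*

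*(ii) Up to $O(\chi(s)^2)$, the eigenvalues of $P$ are $\alpha^2$, $\beta^2$ and $\alpha^2+\beta^2+\xi$, where $\xi^2+\nu^2=c^2$ and $\xi$ decreases from $c$ towards $-c$.*

*(iii) Its active times form a single interval of length at most $C\sqrt\Phi/c$. If completed, this interval has length at least $\sqrt\Phi/c$.*

*Proof.* Put $\Pi=n/\nu$, $p=\operatorname{tr}(P\Pi)$, $\xi=2p-\operatorname{tr}P$ and $\theta'=\theta/\chi^2$. By (7), $\Pi$ is within $O(\theta')$ of a rank-one orthogonal projection, and $P\Pi=p\Pi+O(\theta')$. Substituting in (7) gives
$$\dot\nu=\xi\nu+O(\theta),\qquad\dot\xi=-\nu^2+O(\theta'),\qquad\dot\Pi=O(\theta'),\qquad(P-p\Pi)^{\cdot}=O(\theta').\tag{9}$$
These are the Bianchi II equations with errors. The two eigenvalues other than $p$ are constant up to $O(\theta'(s))$. By the last equation of (7), $\xi^2+\nu^2$ is four times their product, with the same error.

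At time $s$ we therefore have $|\xi|\ge\sigma$. Since $|\nu|/\chi$ is crossing $1$ upwards, $\xi(s)\ge-2\gamma\sigma$. Hence $\xi(s)>0$, and $p(s)$ is the largest eigenvalue. Moreover $\xi$ is strictly decreasing, because $\nu^2\ge\chi^2$. This proves (ii).

There are three phases.

- While $\xi>c/2$, $\log|\nu|$ increases at a rate in $[c/3,2c]$.
- While $|\xi|\le c/2$, we have $\nu^2\ge2c^2/3$, so this phase lasts at most $2/c$.
- While $\xi<-c/2$, $\log|\nu|$ decreases at a rate in $[c/3,2c]$.

Throughout, $\dot\Phi=\sigma\le c$. So $|\nu|/\chi$ and $|\nu|/\eta^2$ increase in the first phase and decrease in the third. As $|\log c|\le C\Phi^{1/10}$, this gives (iii). It also gives $\Phi(t)-\Phi(s)\le6\gamma\Phi(t)+C$. Finally, the first phase lasts at least $\gamma\Phi(s)/(3c)$, and during it $\sigma=(1+o(1))\beta^2$. This proves (i). ∎

A completed transition thus replaces $(\alpha,\beta)$ by $S(\alpha,\beta)+O(\chi(s)^2)$, where
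$$S(\alpha,\beta)=(\alpha-\beta,\beta)\ \text{ if }u>2,\qquad S(\alpha,\beta)=(\beta,\alpha-\beta)\ \text{ if }u<2.\tag{10}$$
This is Euclid's algorithm, and it induces $\mathcal K$ on $u$.

### Improving the bounds (6)

By (S2), (8) and Lemma 4, for $t<T(x)$,
$$\kappa\le30M^2\sigma.\tag{11}$$
By Lemma 4(i), the number $j$ of transitions begun so far is at most $CM\log\Phi\le\Phi^{1/50}$. A transition multiplies $\kappa$ by at least $\frac13-o(1)$, and an epoch multiplies it by $1+o(1)$. Thus $\sigma\ge4^{-j}/(CM^2)\ge e^{-\Phi^{1/20}}$.

By Lemma 4(iii), each active interval contributes at most $CM\sqrt\Phi$ to $\int\kappa\,dt$. Hence $r\ge\exp(-\delta\Phi-\Phi^{0.6})$.

Finally, (7) gives $\dot\kappa\le O(\theta)$ and $|U(t,x)|\le2\kappa$. All the bounds in (6) are improved, so the solution exists up to $T(x)$.

## 4. The shape of a spike

Put $m=m(\Phi)=\lceil120(A+1)M^2/\delta\rceil$, so that $m\le\Phi^{1/40}$. In case (a), take $m_*=m+7$.

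**Lemma 5.** *Suppose $x$ stops by (S1), and let $t_0=\lfloor T(x)\rfloor$. Then $t_0$ is quiet. At time $t_0$ there are an entry $f$ of $n$ and a polynomial $q$ of degree at most $m$ such that $|\hat f-q|\le\eta^{1.6}$ on the unit ball, and some coefficient of $q$ has modulus at least $\eta^{1.1}$.*

*Proof.* By (4) and (5), $\frac d{dt}[U]\le(A+1)\kappa[U]$ at all times, and $\frac d{dt}[U]\le-\kappa[U]$ at active times. In a transition $\kappa\ge c$. By Lemma 4(iii), therefore, $[U]\le\eta^{1.9}$ at the end of each active interval. The same holds at $t=0$, where $[U]\le C\varepsilon^\delta$.

It follows that $T(x)$ lies in a quiet interval that began before $t_0$, and that $[U](t_0)\ge\eta/C$.

Fix $m=m(\Phi(t_0))$ and consider, on this quiet interval,
$$X=[P]_{\le m}+[\Omega]_{\le m}+[U]_{>m}.$$
Here $\|(\Gamma,w)\|\le C\eta$. For the first two terms of $X$, use the ODE form. The equation for $P$ has a source quadratic in $(\Gamma,w)$. In the equation for $\Omega$, the term $-P(t,x)\Omega$ has a good sign, and the rest of $P\Omega$ is at most $C\eta^2$. The derivative terms contribute at most $Cm^2\mathcal E[U]$. Shrinking the ball gives damping at rate at least $z/2$.

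For the last term of $X$, use (4), noting that $mz/4\ge(A+1)\kappa$ by (11). Altogether, up to time $t_0$,
$$\dot X\le-\tfrac12\delta\sigma X+Cm^2\eta^2.$$
Comparison gives $X\le Cm^2\eta^{1.8}$, so $X(t_0)\le\eta^{1.7}$.

Thus some entry $f$ of $n$ has $[f]_{\le m}\ge\eta/C$ and $[f]_{>m}\le\eta^{1.7}$. Let $q$ be the Taylor polynomial of $\hat f$ of degree $m$. By Sobolev embedding, $\hat f-q$ is at most $m^{Cm}\eta^{1.7}$ in $C^m$. Since $m^{Cm}\lesssim1$, both claims follow. ∎

## 5. The asymptotic Kasner parameter

**Lemma 6.** *There is a function $u_0:Q\to\mathbb R$ such that the supremum and Lipschitz constant of $u_0-u_{\rm in}$ tend to zero as $\varepsilon\to0$, and*
$$|u(t,x)-\mathcal K^ju_0(x)|\le\chi(t)$$
*whenever $t\le T(x)$ lies in the $j$-th epoch of $x$.*

*Proof.* **Step 1: an almost conserved quantity.** Call $t\le T(x)$ *near-Kasner* if $|\nu(t,x)|\le4\chi$. Suppose $j$ active intervals precede such a time, and let $S_0,\dots,S_{j-1}$ be their matrices (10). Define
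$$\zeta(t,y)=S_0^{-1}\cdots S_{j-1}^{-1}(\alpha,\beta)(t,y),\qquad V(t,y)=\zeta_1/\zeta_2.$$
The product matrix is nonnegative and unimodular, with entries at most $2^j\lesssim1$. The eigenvalue gaps of $P$ are $\gtrsim1$. This holds also at the stopping time, because $|u-2|>1/M$ before the last bounce. So $V$ is smooth on the ball, and $|\nabla^2V|\lesssim r^{-2}\le\chi^{-0.04}$.

Let $\varrho=\chi^{3/2}$. For $|y-x|\le\varrho$ we have
$$|U(t,y)-U(t,x)|\le\chi^{1.4}.\tag{12}$$
During the epochs of $x$, therefore, $|\dot P(t,y)|\le C\chi^2$. During its transitions, $|\nu(t,y)|\ge\chi/2$, so (9) holds at $y$. At near-Kasner times $\xi$ has the same sign at $y$ as at $x$, so (10) holds at $y$ as well. Summing the errors, for near-Kasner times $t\le t'$,
$$|V(t',y)-V(t,y)|\le\chi(t)^{1.9}\qquad\text{if }|y-x|\le\varrho(t').\tag{13}$$

Let $v(x)$ be $V(t,x)$ at the last Kasner time $t\le T(x)$, or its limit if $T(x)=\infty$. By (13) and Lemma 4(i), at every near-Kasner time,
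$$|v(x)-V(t,x)|\le\chi(t)^{1.88}.\tag{14}$$

**Step 2: its gradient.** Let $s$ be a Kasner time. By Lemma 4(i), we can divide $[0,s]$ at Kasner times $t_i$ so that the ratios $\Phi(t_{i+1})/\Phi(t_i)$ lie in $[1.01,1.03]$, except that the last may be smaller.

On $B(x,\varrho(t_{i+1}))$, the difference $V(t_{i+1},\cdot)-V(t_i,\cdot)$ is at most $\chi(t_{i+1})^{1.8}$, and its Hessian is $\lesssim\chi(t_{i+1})^{-0.04}$. By interpolation, its gradient is at most $C\chi(t_{i+1})^{0.3}$ on the ball of half the radius. Summing,
$$|\nabla(V(s,\cdot)-u_{\rm in})|\le C\chi(0)^{0.3}\quad\text{on }B(x,\varrho(s)/2).\tag{15}$$

**Step 3: two timelines.** Put $h=v-u_{\rm in}$ and $b(x)=\chi(T(x))^{1.7}$, with $b(x)=0$ if $T(x)=\infty$. With $l=C\chi(0)^{0.3}$, we claim that
$$|h(x)-h(x')|\le l|x-x'|+b(x)+b(x').\tag{16}$$
If $2|x-x'|>\varrho(0)$, this follows from (14) at $t=0$. Otherwise, let $t_1$ be the first time at which either $\varrho=2|x-x'|$ or one of the two timelines stops. Let $s$ be the last Kasner time of $x$ with $s\le t_1$.

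By (12), the clocks $\Phi$ of $x$ and $x'$ differ by at most $1$ up to time $t_1$. Thus $s$ is near-Kasner for $x'$. By (12) and the three phases in Lemma 4, each transition of $x$ before $s$ contains exactly one active interval of $x'$, and $x'$ has no others. The matrices $S_i$ agree, since $|u-2|>1/M$. So the two timelines define the same $V(s,\cdot)$.

Now (14) and (15) give $|h(x)-h(x')|\le l|x-x'|+\chi(t_1)^{1.8}$. By the choice of $t_1$, the last term is at most $b(x)$, $b(x')$ or $2\chi(0)^{0.3}|x-x'|$. This proves (16), after enlarging $C$.

**Step 4: conclusion.** Define
$$u_0(x)=u_{\rm in}(x)+\inf_{x'\in Q}\big(h(x')+b(x')+l|x-x'|\big).$$
The infimum is $l$-Lipschitz, and (16) gives $|u_0-v|\le b$. Hence $|u_0(x)-V(t,x)|\le2\chi^{1.7}$ at Kasner times.

Consequently $S_{j-1}\cdots S_0(u_0\zeta_2,\zeta_2)$ is within $\chi^{1.6}$ of $(\alpha,\beta)$, and so lies in the sector $\{\alpha>\beta>0\}$. Each $S_i^{-1}$ maps this sector into the part on which Euclid's step is $S_i$. The ratio of the two components is therefore exactly $\mathcal K^ju_0$. ∎

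## 6. Proof of Theorem 2

### The measure

By Lemma 6, the map $\Psi(x)=(u_0(x),x^2,x^3)$ is uniformly bi-Lipschitz. On each $x^1$-segment of $Q$, the range of $u_0$ is an interval of length at least some $c_0>0$, inside a fixed compact interval $J\subset(1,\infty)$.

*Case (a).* Let $F$ be the set of irrationals $[a_0;a_1,\dots]$ with $1\le a_i\le M_0$ for all $i$. We use two classical facts [16]. Its dimension $d$ tends to $1$ as $M_0\to\infty$. Its $d$-dimensional Hausdorff measure $\mu$ satisfies $\mu(B(u,s))\asymp s^d$ for $u\in F$ and $s\le1$. Choose $M_0$ so that $d>1-\varepsilon_0$ and $F$ meets every subinterval of $J$ of length $c_0/3$. Set $M=M_0+3$.

*Case (b).* Let $\mu$ be Lebesgue measure on $J$, and $d=1$. Let $F$ be the set of irrationals with $a_i\le M_0(1+i)^2$ for all $i$. Since $|\{u\in J:a_i>R\}|\le C/R$, we can choose $M_0$ so that $|Q\setminus u_0^{-1}(F)|<\varepsilon_0|Q|/2$.

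In both cases let $\tilde\mu$ be the pullback of $\mu\otimes dx^2dx^3$ by $\Psi$. Uniformly in $\varepsilon$:

- its total mass is bounded below;
- on each $x^1$-line, an interval of length $s$ has measure at most $Cs^d$;
- its support contains at most $Cr^{-2-d}$ points that are $r$-separated.

### Timelines with $u_0\in F$ do not stop by (S2)

Consider the $j$-th epoch. Let $i$ be the number of indices $j'<j$ with $\mathcal K^{j'}u_0<2$. Lemmas 4 and 6 give $\Phi\ge L(1+\gamma/15)^i$.

Also $u_j:=\mathcal K^ju_0=[a;a_{i+1},a_{i+2},\dots]$ with $1\le a\le a_i$. Hence
$$\min(u_j-1,\,|u_j-2|,\,1/u_j)\ge\big(2+\max(a_i,a_{i+1},a_{i+2})\big)^{-1}.$$
In both cases the right side exceeds $1/M+\chi$ when $L$ is large. Lemma 6 now excludes (S2).

### Few timelines stop by (S1)

Suppose a polynomial in one variable, of degree at most $m$, has a coefficient of modulus at least $1$. For $0<s\le1$, its modulus on $[-1,1]$ is at least $(s/3)^m$ outside $m$ intervals of length $2s$. To see this, write it as $a\prod(y-y_i)$. Then $|a|\prod(1+|y_i|)\ge1$, and $|y-y_i|\ge s$ implies $|y-y_i|\ge s(1+|y_i|)/3$.

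Apply this successively in $y^3,y^2,y^1$ to the polynomial $q$ of Lemma 5, with $(s/3)^{3m}=\eta^{0.4}$. It follows that the part of $B(x,r)$ where $|q|\le C\eta^{1.6}$ has $\tilde\mu$-measure at most $Cms^dr^{2+d}$.

Sort the points of $\operatorname{supp}\tilde\mu$ that stop by (S1) into classes according to three integers: $t_0$, $\varphi=\lfloor\Phi(t_0)\rfloor$, and the dyadic size of $r(t_0)$. By (6), there are at most $\exp(C\varphi^{1/10})$ classes for each $\varphi$.

If $x'\in B(x,r)$ is in the same class as $x$, then $t_0$ is quiet for $x'$. So $|n(t_0,x')|\le C\eta^2$, and $x'$ lies in the sublevel set just estimated. Each class is covered by $Cr^{-2-d}$ such balls centred at its own points. The total outer measure is therefore at most
$$\sum_{\varphi\ge L-1}\exp\big(C\varphi^{1/10}-C^{-1}\varphi^{1/2-1/40}\big),$$
which tends to zero as $L\to\infty$.

We can thus choose a compact set $G\subset\{T=\infty\}\cap u_0^{-1}(F)$ with $\tilde\mu(G)>0$. The mass distribution principle gives $\dim_HG\ge2+d$. In case (b), $\tilde\mu$ is comparable to Lebesgue measure, so we can arrange $|G|>(1-\varepsilon_0)|Q|$. The assertion about null sets holds because $\Psi$ is bi-Lipschitz.

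### The timelines in $G$ are BKL timelines

By (6), $\Phi\to\infty$. Properties 3 and 4 follow from (8) and Lemmas 3, 4 and 6.

Causal curves have coordinate speed at most $|E|\le Ce^{-\Phi}$, which gives property 2. Since $\kappa\ge3\sigma$, we have $N\le N(0)e^{-3(\Phi-L)/2}$, so the proper length is finite.

By Lemma 4(i), there are arbitrarily late Kasner times. At these times, the Gauss and Codazzi equations show that the electric and magnetic parts of the Weyl tensor are $N^{-2}(PK+O(\chi))$ and $N^{-2}O(\chi)$. By (8), the Kretschmann scalar is
$$8N^{-4}\big(|PK|^2+O(\chi)\big)\ge N^{-4}\sigma^4\to\infty.$$

### Timelines with finitely many bounces

**Definition.** A point $x$ is *Kasner-like of type* $(m,T_0,z,r_0)$ if the solution exists for all $t\ge0$ on a cone about $x$ with $r(0)<1/2$, and for $t\ge T_0$,
$$\begin{gathered}r(t)=r_0e^{-zt},\qquad P(t,x)\ge100z,\qquad4A\operatorname{tr}P(t,x)\le mz,\\ \|\hat U-(P(t,x),0,0)\|_{C^{m+5}}+r^{-1}\|\hat E\|_{C^{m+5}}\le t^{-2}.\end{gathered}\tag{17}$$
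Here $m\ge5$ and $T_0\ge1$ are integers, $z,r_0>0$ are rational, and $C_0T_0^{-2}<z$.

Suppose $x\in G$ has a last epoch. There $|\dot P|\le C\chi^2$, so $P(t,x)$ converges and $\sigma\to\sigma_\infty>0$. The rate in (5) tends to $\delta\sigma_\infty$. Choose a rational $z\in(\delta\sigma_\infty,2\delta\sigma_\infty)$ and a large $r_0$, and replace $r$ by $\min(r,r_0e^{-zt})$.

Then $[U]\le\eta$ and Lemma 3 give (17) for large $T_0$. In case (a) we use $m=m_*-7$ and (11). In case (b) any large $m$ works. This completes the proof of Theorem 2. ∎

## 7. Kasner-like points are not generic

Let $\mathcal C$ be the linearized constraint operator. It maps $H^{j+1}\times H^j$ to $H^{j-1}$ and is underdetermined elliptic. Elements of $\ker\mathcal C^*$ are called Killing initial data (KIDs). They are smooth, and their 1-jets satisfy a linear ODE along every curve. On a connected set, a KID is therefore determined by its 1-jet at one point [17].

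**Theorem 3.** *Let $\mathcal X$ be an open set of gauged vacuum data on $\mathbb T^3$, either smooth or Gevrey (with $e,N\in\mathcal G^2$). Assume that no datum in $\mathcal X$ has a nonzero KID on the complement of a closed ball of radius at most $1/2$. In the Gevrey case, assume that $g$ is sufficiently close to the Euclidean metric in $\mathcal G^2$. Then the data having a Kasner-like point form a meagre subset of $\mathcal X$.*

We need two facts about the constraints.

**Lemma 7.** *Let $D$ be a smoothly embedded closed ball. Let $O$ be either a larger open ball containing $D$, with vacuum data near $\overline O$, or all of $\mathbb T^3$ if there are no nonzero KIDs on $\mathbb T^3\setminus D$. Every $H^{j+1}\times H^j$ solution of $\mathcal C\mathsf h=0$ near $D$ is a limit, in that norm on $D$, of smooth solutions on $\overline O$. Moreover, $\mathcal C$ is surjective on any ball.*

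*Proof.* Extend the background smoothly to $\mathbb T^3$. By ellipticity, $\mathcal C:C^\infty(\mathbb T^3)\to C^\infty(\overline O)$ has closed range of finite codimension, and likewise in Sobolev spaces.

Consider a continuous functional on $(H^{j+1}\times H^j)(D)$ that annihilates the smooth solutions on $\overline O$. By the closed range theorem it equals $\mathcal C^*Y$ for a distribution $Y$ supported in $\overline O$. Outside $D$, $Y$ is a KID. It vanishes there, by hypothesis or by unique continuation from outside $\overline O$. Ellipticity gives $Y\in H^{1-j}$. Thus $\langle\mathcal C^*Y,\mathsf h\rangle=\langle Y,\mathcal C\mathsf h\rangle=0$ for every solution $\mathsf h$ near $D$. The Hahn–Banach theorem gives the approximation.

A cokernel element on a ball is a KID supported in the closed ball, and so is zero. ∎

**Lemma 8.** *At each point of $\mathcal X$, the tangents to smooth curves in $\mathcal X$ are $C^\infty$-dense in the smooth solutions of the linearized constraints.*

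*Proof.* Variations of the lapse and rotations of the frame are unconstrained, so it suffices to consider $(g,k)$. On a closed manifold without KIDs, $\mathcal C$ is surjective, and the smooth vacuum data form a manifold with tangent space $\ker\mathcal C$ [17]. This proves the smooth case.

In the Gevrey case, let $R:\mathcal G^0\to\mathcal G^2\times\mathcal G^1$ be a homogeneous Fourier multiplier that is a right inverse, modulo constants, of the Euclidean principal part of $\mathcal C$. The embeddings $\mathcal G^{s+1}\subset\mathcal G^s$ are compact. So on $\mathcal G^0$, the operator $\mathcal CR$ is the identity plus a small operator plus a compact one, and has index zero. On $C^\infty$ it is elliptic with principal symbol near the identity, and again has index zero.

Since $\mathcal C$ is onto $C^\infty$, we can add to $R$ a finite-rank operator, with values in trigonometric polynomials, so that $\mathcal CR$ is invertible on $C^\infty$. It is then injective on $\mathcal G^0$, hence invertible there. By the implicit function theorem, the Gevrey data form a manifold with tangent space $\ker\mathcal C$.

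The projection $I-R(\mathcal CR)^{-1}\mathcal C$ onto the kernel is continuous in both topologies. Applying it to trigonometric approximations of a smooth solution proves the density. ∎

### Proof of Theorem 3

**Step 1: reduction.** Fix a type. The pairs (datum, $x$) for which the solution exists on a cone up to $T_0$, with base radius below $1/2$ and top radius $r_0e^{-zT_0}$, form an open set. The Kasner-like pairs of this type are relatively closed in it, by continuous dependence and the continuation criterion. So the set of all Kasner-like pairs is a countable union of closed sets $\mathcal Z_i$, each of a single type.

For each closed rational ball $\mathcal B\subset\mathbb T^3$, the set of data having a point of $\mathcal Z_i$ in $\mathcal B$ is closed. The union of the boundaries of these countably many sets is meagre.

Suppose a datum outside this union has a Kasner-like point $x_0$. Then for every neighbourhood of $x_0$, all sufficiently close data have a Kasner-like point of the same type in that neighbourhood. We derive a contradiction.

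By (17) and the ODE form, $|\dot P(t,x)|\le Ct^{-2}$ at a Kasner-like point. So $U(t,x_0)\to U_\infty=(P_\infty,0,0)$, and by (2), $P_\infty$ has the form (8). After a constant rotation, $K_\infty$ is diagonal with first entry $-\alpha\beta$. Put $\lambda=2\alpha\beta\ge200z$.

**Step 2: a chart at a late time.** Fix a small $\varepsilon_1>0$. At a late time $T$, set $X_a=E_a/\varepsilon_1$ and use exponential coordinates, as in [18]:
$$\psi(y)=\exp(y^aX_a)(x_0),\qquad|y|\le10.$$
By (17), as $T\to\infty$, both $(\psi-x_0)/r(T)$ and $U\circ\psi-U_\infty$ tend to zero in $C^{m+5}$.

Let $\Theta(y)$ be the matrix of the pulled-back coframe dual to $X_a$. By Cartan's structure equation,
$$\partial_s\big(s\Theta(sy)\big)=I+\varepsilon_1^{-1}\Gamma(\psi(sy))*y*s\Theta(sy).$$
Hence $\Theta\to I$ in $C^{m+5}$. So $\psi$ is a local diffeomorphism, and $E_a\to\varepsilon_1\partial_a$ in these coordinates.

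The map $\psi$ is injective on $|y|\le2$. Indeed, any two distinct points there are joined by the time-one flow of a nonzero constant combination of the $X_a$. If they had the same image, this nowhere vanishing field would have a closed orbit of period one. That is impossible, because its Lipschitz constant in the original coordinates tends to zero.

Also $E_a\log N\to0$. So, up to a constant scale, the data in this chart converge to Kasner data in $C^{m+5}$.

**Step 3: an unstable perturbation.** At the limiting Kasner data, replace $E_2$ by $E_2-sy^3\partial_1$, keeping $P$ and $N$ fixed. Then $\Gamma=\operatorname{diag}(s,0,0)$ and $w=0$, so (2) holds up to order $s^2$. This gives a solution of the linearized constraints with $\delta\Gamma_{11}=1$, whose variations $(\delta U,\delta E)$ are bounded independently of $\varepsilon_1$. It is the linearized Bianchi II mode; compare [12].

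The limiting operator $\mathcal C$ is surjective on the ball $|y|\le2$. So for large $T$, the actual data have a solution of the linearized constraints there that is arbitrarily close to this one in $H^{m+3}\times H^{m+2}$.

We next approximate it by a solution coming from $t=0$. The background exists up to time $T$ on a slightly widened cone. By Lemma 7, approximate our solution on $\psi(\{|y|\le3/2\})$ by a smooth solution on the widened top ball. Solve the linearized equations backwards for a short time $\Delta$. The result is defined near the closed ball $B(x_0,r(T-\Delta))$.

Apply Lemma 7 again and repeat. The step $\Delta$ is uniform, so we reach $t=0$ after finitely many steps. There we use Lemma 7 with $O=\mathbb T^3$, and then Lemma 8. By the linear energy estimates on the cone, the total error at time $T$ can be made as small as we like.

We obtain a smooth curve of data in $\mathcal X$, with parameter $s$, through the given datum. Its first variation at time $T$ is as close as we like to the model in $H^{m}\cap C^2$ on $|y|\le3/2$.

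**Step 4: growth.** By Step 1, for every small $s$ the corresponding datum has a Kasner-like point $x(s)$ of the fixed type, as close to $x_0$ as we like. Take small $s\ne s'$, with solutions $(U,E)$ and $(U',E')$.

We compare them in the coordinates $y$, on the balls of radius $\rho=e^{-z(t-T)}$ centred at $\psi^{-1}(x(s))$. We do so for as long as
$$r(t)\ge2|x(s)-x(s')|.\tag{18}$$
The images of these balls lie in both cones. After rescaling to the unit ball, both solutions satisfy
$$\|U-U_\infty\|_{C^{m+1}}+\rho^{-1}\|E\|_{C^{m+1}}\le C\varepsilon_1.$$
For $U$, this follows from (17) and the chain rule when $T$ is large. For the $y$-components of $E$, it holds at time $T$ and is propagated by $\dot E=-PE$, since $P_\infty\ge100z$. Here and below, $C$ is independent of $\varepsilon_1$.

Let $W=(U-U',(E-E')/\rho)$, measured in the norm of Section 3 with $m_*=m$. In the ODE form, the constant-coefficient part of its equation is
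$$(\delta P,\delta\Gamma,\delta w,\delta E)\mapsto\big(0,\ -K_\infty\delta\Gamma-\delta\Gamma K_\infty,\ -P_\infty\delta w,\ (z-P_\infty)\delta E\big).$$
This map is symmetric. It has the eigenvalue $\lambda$ on $\delta\Gamma_{11}$, and all its other eigenvalues are nonpositive. At orders below $m$, all the remaining terms are bounded by $C\varepsilon_1\|W\|$. At orders $1\le\ell<m$, shrinking the ball lowers the growth rate by at least $z/2$. At order $m$ we use (3) as in Lemma 2, and obtain the rate $A\kappa-mz/2\le0$ with the same error.

Let $Z$ be the value of $\delta\Gamma_{11}$ at the centre. Let $Z'$ be $[W]$ plus the norm of the other components of $W$ at the centre. We have shown that
$$|\dot Z-\lambda Z|\le C\varepsilon_1(|Z|+Z'),\qquad\dot Z'\le(\lambda-z/2)Z'+C\varepsilon_1(|Z|+Z').$$
By Step 3, at time $T$ we have $|Z|\ge|s-s'|/2$ and $Z'\le C_1|Z|$, with $C_1$ independent of $\varepsilon_1$. For small $\varepsilon_1$ the inequality $Z'\le C_1|Z|$ is preserved, and $|Z|$ grows at rate at least $\lambda/2\ge100z$.

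But $|Z|\le1$ as long as (18) holds. Therefore
$$|s-s'|\le C_T\,|x(s)-x(s')|^{100}.$$

Cover $\mathbb T^3$ by $Ch^{-3}$ cubes of side $h$. The parameters $s$ with $x(s)$ in a given cube form a set of diameter at most $Ch^{100}$. Letting $h\to0$ shows that an interval of parameters has measure zero, a contradiction. ∎

## 8. Proof of Theorem 1

**Reference data.** Fix $\bar u>1$ and a small $a>0$. The tensor
$$\tau=\operatorname{diag}p(\bar u)-\tfrac13I+a\operatorname{diag}(\cos x^3-\cos x^2,\ \cos x^1-\cos x^3,\ \cos x^2-\cos x^1)$$
is trace-free and divergence-free for the Euclidean metric $g_0$. Set
$$g=\phi^4g_0,\qquad k=\varepsilon^{-1}(\phi^{-2}\tau+g/3),\qquad N=\varepsilon,\qquad e_a=\phi^{-2}\partial_a.$$
The constraints reduce to the Lichnerowicz equation
$$-8\varepsilon^2\Delta\phi+\tfrac23\phi^5-|\tau|^2\phi^{-7}=0.$$
For $a=0$ it is solved by $\phi=1$, with linearization $8(1-\varepsilon^2\Delta)$. The inverse of this operator is bounded on each $\mathcal G^s$, uniformly in $\varepsilon$. For small $a$, the contraction principle gives a solution with $\|\phi-1\|_{\mathcal G^4}\le Ca$. As $\varepsilon\to0$, it converges in $\mathcal G^2$ to $(\frac32|\tau|^2)^{1/12}$.

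Thus $E,\Gamma,w$ have $\mathcal G^0$ norm at most $C\varepsilon$, and $K\to\frac13I+\sqrt{2/3}\,\tau/|\tau|$ in $\mathcal G^2$. The limit is a field of Kasner matrices with distinct eigenvalues. Its parameter $u$ is analytic and nonconstant, so its critical set is null.

We can therefore cover all but an arbitrarily small fraction of $\mathbb T^3$ by finitely many disjoint cubes, on each of which some $\partial_iu$ is bounded away from zero. Moreover $|\partial^\iota f|\le4^\ell(\ell!)^2\|f\|_{\mathcal G^0}$ for $|\iota|=\ell$. So the hypotheses of Theorem 2 hold strictly on these cubes, after permuting coordinates, with $\Lambda$ independent of $\varepsilon$.

Fix a small $\varepsilon$. The hypotheses persist on a Gevrey neighbourhood of the gauged data. For finite $m_*$ they persist on a $C^\infty$ neighbourhood. This proves (a) and (b). The Gauss–Kuzmin statistics follow from the assertion about null sets in Theorem 2 and the ergodicity of the Gauss map.

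**Absence of KIDs.** The reference data have constant mean curvature. The lapse part $f$ of a global KID therefore solves $\Delta_gf=|k|^2f$, and so vanishes. Its shift preserves $g$ and $k$. It is thus a conformal Killing field of the flat torus, hence a translation, and it preserves $\tau$. So it is zero.

The reference data are analytic, by elliptic regularity. Local KIDs of analytic data continue along all paths [19]. A KID on the complement of a small closed ball therefore extends across the ball, and so vanishes.

Choose finitely many closed balls of radius $1$ such that every ball of radius $1/2$ lies in one of them. Having no KIDs on their complements is an open condition: KIDs of converging data, normalized by their 1-jets at a point, have a subsequence converging to a nonzero KID. Hence Theorem 3 applies on a neighbourhood of the reference data.

**Genericity.** Shrink this neighbourhood to a product $\mathcal U\times\mathcal V$, where $\mathcal U$ consists of geometric data and $\mathcal V$ of lapses and rotations of the frame $g^{-1/2}\partial$. Both factors are Polish spaces. By Theorem 3 and the Kuratowski–Ulam theorem, for a residual set of data in $\mathcal U$ there is a residual set of gauges with no Kasner-like point. For these, Theorem 2 shows that every timeline in $G$ is oscillatory. This proves (c). ∎

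## References

1. V. Belinskii, I. Khalatnikov, E. Lifshitz, Adv. Phys. 19 (1970), 525–573; Adv. Phys. 31 (1982), 639–667.
2. G. Fournodavlos, I. Rodnianski, J. Speck, *Stable Big Bang formation for Einstein's equations: the complete sub-critical regime*, J. Amer. Math. Soc. 36 (2023).
3. H. Oude Groeniger, O. Petersen, H. Ringström, *Formation of quiescent big bang singularities*, arXiv:2309.11370. A. Franco-Grisales, H. Ringström, *Complete asymptotics in the formation of quiescent big bang singularities*, arXiv:2602.02373.
4. F. Beyer, T. Oliynyk, *Localized big bang stability for the Einstein-scalar field equations*, Arch. Ration. Mech. Anal. 248 (2024). A. Franco-Grisales, *Localized formation of quiescent big bang singularities*, arXiv:2604.02104.
5. G. Fournodavlos, J. Luk, *Asymptotically Kasner-like singularities*, Amer. J. Math. 145 (2023).
6. H. Ringström, *The Bianchi IX attractor*, Ann. Henri Poincaré 2 (2001).
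7. B. Brehm, *Bianchi VIII and IX vacuum cosmologies: almost every solution forms particle horizons and converges to the Mixmaster attractor*, arXiv:1606.08058.
8. F. Béguin, Class. Quantum Grav. 27 (2010). S. Liebscher, J. Härterich, K. Webster, M. Georgi, Comm. Math. Phys. 305 (2011). M. Reiterer, E. Trubowitz, arXiv:1005.4908.
9. F. Béguin, T. Dutilleul, *Chaotic dynamics of spatially homogeneous spacetimes*, Comm. Math. Phys. 399 (2023).
10. B. Berger, V. Moncrief, *Exact U(1) symmetric cosmologies with local Mixmaster dynamics*, Phys. Rev. D 62 (2000).
11. W. Li, *BKL bounces outside homogeneity: Gowdy symmetric spacetimes*, arXiv:2408.12427.
12. O. Petersen, *The linear instability of Kasner spacetimes*, arXiv:2609.20809.
13. W. C. Lim, L. Andersson, D. Garfinkle, F. Pretorius, *Spikes in the Mixmaster regime of $G_2$ cosmologies*, Phys. Rev. D 79 (2009).
14. C. Uggla, H. van Elst, J. Wainwright, G. Ellis, *Past attractor in inhomogeneous cosmology*, Phys. Rev. D 68 (2003).
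15. Y. Choquet-Bruhat, T. Ruggeri, *Hyperbolicity of the 3+1 system of Einstein equations*, Comm. Math. Phys. 89 (1983).
16. V. Jarník, Prace Mat.-Fiz. 36 (1928–29). R. D. Mauldin, M. Urbański, Proc. London Math. Soc. 73 (1996).
17. V. Moncrief, J. Math. Phys. 16 (1975). A. Fischer, J. Marsden, V. Moncrief, Ann. Inst. H. Poincaré A 33 (1980).
18. A. Nagel, E. Stein, S. Wainger, *Balls and metrics defined by vector fields I*, Acta Math. 155 (1985).
19. K. Nomizu, *On local and global existence of Killing vector fields*, Ann. of Math. 72 (1960).
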